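\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{enumitem}

\newcommand{\kk}{\mathsf{k}}
\newcommand{\bF}{\mathbb F}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\Br}{\mathsf{Br}}
\newcommand{\End}{\mathsf{End}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Rad}{\mathsf{Rad}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\ep}{\varepsilon}
\newcommand{\phat}{{}^{^\wedge}_p}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
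\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}

\title[The modular isomorphism problem in class two]
{Classifying spaces of $p$-groups of class two \\
and the modular isomorphism problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 20C05, Secondary: 16S34, 20D15, 20J06, 55R35}
\keywords{$A_\infty$ algebras, classifying spaces, finite $p$-groups,
gradings, isoclinism, modular isomorphism problem}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime. We prove that a finite $p$-group of
nilpotency class two is determined up to isomorphism by its group
algebra over any field of characteristic $p$. Equivalently, its
classifying space is determined by the cochains as an $A_\infty$
algebra. For $p=2$, we prove that such a group is determined up to
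isoclinism.
\end{abstract}

\maketitle

\section{Motivation}

Let $G$ be a finite group and $\kk$ a field of characteristic $p$.
Benson~\cite{Benson} studies $G$ through the $A_\infty$ algebra of
cochains $C^*BG$ and its Koszul dual $C_*\Omega BG\phat$. A basic
question about this approach is how much of the group these algebras
remember. For a $p$-group, the $E_\infty$ algebra $C^*BG$ determines
$G$, while the $A_\infty$ algebra carries the same information as the
ring $\kk G$; see Sections~1.1 and~1.4 of~\cite{Benson}. So for
$p$-groups the question is the \emph{modular isomorphism problem},
which appears in Brauer's survey~\cite{Brauer}: does $\kk G\cong\kk H$
imply $G\cong H$?

The answer is positive for abelian groups, by Deskins~\cite{Deskins}.
It is negative for $2$-groups of nilpotency class three, by
Garc\'ia-Lucas, Margolis and del R\'io~\cite{GMR}. Between these lies
class two, a long-standing case of the problem; see the survey of
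Margolis~\cite{Margolis}. The closest earlier results are as follows.
Extending work of Passi and Sehgal~\cite{PS}, Sandling~\cite{Sandling}
dealt with groups of class two whose derived subgroup is elementary
abelian, over $\bF_p$. Broche and del R\'io~\cite{BR} treated two
generator groups of class two, and Garc\'ia-Lucas and
Margolis~\cite{GM} treated those with cyclic centre. Larger fields
bring further difficulties, even for small groups; see Margolis and
Sakurai~\cite{MS}.

In characteristic zero the picture is clearer. Roggenkamp and
Scott~\cite{RS} proved that a finite $p$-group is determined by its
group ring over the $p$-adic integers. Campos, Petersen, Robert-Nicoud
and Wierstra~\cite{CPRW} proved that commutative DG algebras over a
field of characteristic zero which are quasi-isomorphic as associative
algebras are quasi-isomorphic as commutative algebras.

\section{Summary of results}

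We settle class two at all odd primes. There is no restriction on the
exponent, the number of generators, or the field.

\begin{theorem}\label{th:main}
Let $p$ be odd, let $\kk$ be any field of characteristic $p$, and let
$G$ and $H$ be finite $p$-groups, with $G$ of nilpotency class at most
two. If $\kk G\cong\kk H$ as $\kk$-algebras then $G\cong H$.
\end{theorem}

The first half of the proof works at every prime, and gives the
following.

\begin{theorem}\label{th:isoclinic}
Let $p$ be any prime, and let $\kk$, $G$ and $H$ be otherwise as in
Theorem~\ref{th:main}. If $\kk G\cong\kk H$ then $G$ and $H$ are
isoclinic.
\end{theorem}

For classifying spaces, Theorem~\ref{th:main} says that the higher
commutativity of the cochains is not needed in order to recover these
groups.

\begin{corollary}\label{co:BG}
Let $p$ be odd, let $G$ be a finite $p$-group of class at most two,
and let $H$ be any finite group. If $C^*(BG;\kk)$ and $C^*(BH;\kk)$
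are quasi-isomorphic as $A_\infty$ algebras then $BH\phat\simeq BG$.
\end{corollary}

\begin{corollary}\label{co:blocks}
Over an algebraically closed field of odd characteristic, suppose that
two nilpotent blocks are Morita equivalent, and that one of them has
defect groups of class at most two. Then their defect groups are
isomorphic.
\end{corollary}

Here is the plan of the proof. In Section~\ref{se:twists} we pass to a
central extension $\hat G$ of $G$, and construct families of
automorphisms of $\kk\hat G$, which we call twists. There are enough
twists to lift an isomorphism $\kk G\to\kk H$ to the central
extensions (Section~\ref{se:lifting}), and then to adjust it until it
respects the gradings by the abelianisations
(Section~\ref{se:gradings}). This recovers the commutator map. It
remains to recover the power map at the same time. In
Section~\ref{se:centre} we show that the isomorphism gives a nonlinear
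change of coordinates whose Jacobian preserves commutators. In
Sections~\ref{se:dlog}--\ref{se:linear} we replace this by a linear
change of coordinates.

Several ingredients are adapted from elsewhere. Twists are analogous
to cluster transformations of quantum tori~\cite{FG}. The argument of
Section~\ref{se:gradings} is modelled on Chevalley's proof of the
conjugacy of Cartan subalgebras, and on its modular versions due to
Winter~\cite{Winter} and Premet~\cite{Premet}.
Section~\ref{se:doubling} imitates the description of a symplectic map
by a generating function. The linear algebra of adjoint pairs comes
from the theory of hermitian categories~\cite{QSS}; it was applied to
groups of class two by Wilson~\cite{Wilson}.

\section{Notation and conventions}

We may extend scalars, so until Section~\ref{se:proofs} we assume that
$\kk$ is algebraically closed. We write $W$ for its ring of Witt
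vectors, and $F$ for the Frobenius automorphism of $\kk$ or $W$.
Commutators in groups are $[g,h]=ghg^{-1}h^{-1}$. The group algebra of
a finite $p$-group is local, so isomorphisms preserve the
augmentation.

\begin{notation}
Let $\Br\colon Z(\kk G)\to\kk Z(G)$ be the Brauer homomorphism, which
discards the non-central class sums. Its kernel is
$Z(\kk G)\cap[\kk G,\kk G]$. So an isomorphism
$\phi\colon\kk G\to\kk H$ induces an isomorphism
$\phi_Z\colon\kk Z(G)\to\kk Z(H)$.
\end{notation}

Fix an isomorphism $\phi\colon\kk G\to\kk H$, with $G$ of class at
most two. The algebra $\kk G$ determines its largest commutative
quotient $\kk[G/G']$ and the image of $\kk Z(G)$ there. So it
determines $|G'|$ and $|G'\cap Z(G)|$, and hence $H$ also has class at
most two. Both groups have the same minimal number $r$ of generators,
namely the dimension of $\Rad(\kk G)/\Rad^2(\kk G)$.

\begin{notation}\label{no:covers}
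Set $C=G'$ and $q=p^N=|G|^2$. Choose a surjection $\bZ^r\to G/C$, and
form the fibre products
\[ \Gamma=G\times_{G/C}\bZ^r,\qquad \hat G=G\times_{G/C}(\bZ/q)^r. \]
These have class at most two and derived subgroup $C$, and their
abelianisations are $\bZ^r$ and $(\bZ/q)^r$. The maps
$\Gamma\to\hat G\to G$ take each conjugacy class bijectively to a
conjugacy class, and induce isomorphisms on Frattini quotients. The
kernel of $\Gamma\to\hat G$ consists of the $q$th powers. We define
$\hat H$ in the same way, so that $|\hat G|=|\hat H|$. We write $I$
for the ideal of $\kk\hat G$ generated by the $z-1$ with $z\in C$.
\end{notation}

\begin{lemma}\label{le:exponent}
The group $1+\Rad(\kk\hat G)$ has exponent dividing $q$.
\end{lemma}
\begin{proof}
Put $n=|G|$. We have $I^n=0$ and $[\kk\hat G,I^i]\subseteq I^{i+1}$.
So $\mathrm{ad}(x^n)=(\mathrm{ad}\,x)^n=0$ for every $x=\sum x_gg$.
The element $x^n-\sum x_g^ng^n$ is therefore central. It lies in $I$,
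so its $n$th power is zero. Hence $x^q=\sum x_g^qg^q=(\sum x_g)^q$.
\end{proof}

\section{Twists}\label{se:twists}

Let $m\in\Gamma$, and let $M=[m,\Gamma]$, a subgroup of $C$. The
conjugacy class of $m$ is $\Sigma=mM$, and its elements commute with
each other. Let $\Sigma'=m^pM^p$ be the class of $m^p$. Using the
$p$th power map $\Sigma\to\Sigma'$, define the $\Gamma$-module
\[ V_\Sigma=\bZ\Sigma\big/p\ker(\bZ\Sigma\to\bZ\Sigma')
\;\cong\;\bF_p\Sigma\times_{\bF_p\Sigma'}\bZ\Sigma'. \]
It has an augmentation $\ep\colon V_\Sigma\to\bZ$.

\begin{lemma}\label{le:cocycle}
Every $1$-cocycle $d\colon\Gamma\to\bF_p\Sigma$ lifts to a $1$-cocycle
$\tilde d\colon\Gamma\to V_\Sigma$.
\end{lemma}
\begin{proof}
We must lift the composite $d'\colon\Gamma\to\bF_p\Sigma'$ to
$\bZ\Sigma'$. Coboundaries lift. So by Shapiro's lemma it is enough to
lift the corresponding homomorphism $C_\Gamma(m^p)\to\bF_p$ to $\bZ$.
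Since $C_\Gamma(m^p)/C$ is free abelian, it suffices to show that
$d'(z)=0$ for $z\in C$.

If $m$ is central then $d$ is a homomorphism, and this is clear.
Otherwise, $|\Sigma|/|\Sigma'|$ is divisible by $p$. Since $z$ is
central, $d(z)$ is invariant, so it is a multiple of the sum of the
elements of $\Sigma$. That sum maps to zero in $\bF_p\Sigma'$.
\end{proof}

\begin{definition}\label{def:twist}
Let $\tilde d$ be as above, and let $\lambda=\ep\tilde d$, a
homomorphism $\Gamma\to\bZ$. For $s\in\kk$, set $f_s(x)=1+s(x-1)$.
Since $f_s(x)^p$ depends only on $x^p$, the assignment
$x\mapsto f_s(x)$ for $x\in\Sigma$ defines an equivariant homomorphism
$f_s\colon V_\Sigma\to1+\Rad(\kk\hat G)$. So
\[ \mu_s(g)=f_s(\tilde d(g))\,g \]
is a homomorphism $\Gamma\to1+\Rad(\kk\hat G)$. By
Lemma~\ref{le:exponent} it defines an endomorphism $\mu_s$ of
$\kk\hat G$. When it is invertible, we call it a \emph{twist} along
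$m$.
\end{definition}

The family $\mu_s$ is polynomial in $s$, and $\mu_0$ is the identity.
On $\Rad/\Rad^2\cong\kk^r$ it induces $g\mapsto g+s\lambda(g)m$, so it
is invertible exactly when $1+s\lambda(m)\ne0$. Regarding $d(g)$ as an
element of the group algebra, we have
\begin{equation}\label{eq:derivative}
\tfrac{d}{ds}\mu_s(g)\big|_{s=0}=(d(g)-\lambda(g))\,g.
\end{equation}

\begin{lemma}\label{le:twist-centre}
Let $p$ be odd, and let $p^a$ be the order of $m$ modulo $Z(\Gamma)$.
\begin{enumerate}[label={\rm(\roman*)}]
\item For $\zeta\in Z(\Gamma)$, the integer $\lambda(\zeta)$ is
divisible by $p^a$, and
$\Br\,\mu_s(\zeta)=f_s(m)^{\lambda(\zeta)}\zeta$.
\item For $g,h\in\Gamma$ we have
$[m,h]^{\lambda(g)}[g,m]^{\lambda(h)}=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The element $\tilde d(\zeta)$ is invariant. The fibre product
description shows that the invariants of $V_\Sigma$ are generated by
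two elements. Their augmentations are $|M|$ and $p|M^p|$, and their
images under $f_s$ are
\[ \prod_{x\in\Sigma}f_s(x)\qquad\text{and}\qquad
\prod_{x\in\Sigma'}f_{s^p}(x). \]
Both augmentations are divisible by $p^a$, which is the exponent of
$M$. Write $f_s(x)=(1-s)+sx$, and expand the first product as a sum
over subsets of $\Sigma$. Each orbit of $\Gamma$ of length greater
than one contributes a relative trace, which is killed by $\Br$. The
only fixed subsets are $\varnothing$ and $\Sigma$. The product of the
elements of $M$ is trivial because $p$ is odd. So $\Br$ sends the
first product to
\[ (1-s)^{|M|}+(sm)^{|M|}=f_s(m)^{|M|}. \]
Likewise it sends the second to $f_s(m)^{p|M^p|}$. This proves (i).

(ii) The map $\mu_1$ is an endomorphism of the group $\hat G$, with
$\mu_1(g)\in m^{\lambda(g)}gC$. By (i), it fixes $C$ pointwise. So
$[m^{\lambda(g)}g,m^{\lambda(h)}h]=[g,h]$.
\end{proof}

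\section{Lifting the isomorphism}\label{se:lifting}

Let $X$ be the affine $\kk$-scheme whose points over a commutative
$\kk$-algebra $S$ are the homomorphisms
$\Gamma\to(\kk G\otimes S)^\times$. Let $\pi\in X(\kk)$ be the natural
map.

\begin{lemma}\label{le:smooth}
The scheme $X$ is smooth at $\pi$.
\end{lemma}
\begin{proof}
The tangent space at $\pi$ is $Z^1(\Gamma,\kk G)$, for the conjugation
action. It is spanned by cocycles $d_1,\dots,d_n$, each with values in
some $\bF_p\Sigma$. Compose the corresponding families $\mu_{s_i}$,
project to $\kk G$, and multiply by a character of $\Gamma$. This
gives a morphism $\mathbb A^n\times\mathbb G_m^r\to X$ taking $(0,1)$
to $\pi$. By~\eqref{eq:derivative} its differential there is
surjective.

Restrict it to a smooth subvariety through $(0,1)$ on which the
differential is bijective, of dimension $e$ say. Then the completed
local ring of $X$ at $\pi$ is a quotient of a power series ring in $e$
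variables, and also maps onto one. So it is a power series ring.
\end{proof}

\begin{proposition}\label{pr:lift}
The isomorphism $\phi$ lifts to an isomorphism
$\hat\phi\colon\kk\hat G\to\kk\hat H$.
\end{proposition}
\begin{proof}
Let $S=\kk[(\bZ/q)^r]$, and let $\mathfrak n$ be the kernel of
$S\to\kk[H/H']$. Grade $\kk H\otimes S$ by $H/H'$, giving
$h\otimes v$ the degree $\bar h-\bar v$. The degree zero part is
$\kk\hat H$. The nilpotent ideal $\kk H\otimes\mathfrak n$ is
homogeneous. Let $A_i=\kk H\otimes S/\mathfrak n^i$. The degree zero
part of $A_1$ is $\kk H$, so $\phi\pi$ gives a homomorphism
$\rho_1\colon\Gamma\to A_1^\times$ with values of degree zero.

Suppose that we have lifted it to $\rho_i\colon\Gamma\to A_i^\times$,
with values of degree zero. Identifying $\kk H$ with $\kk G$ by
$\phi$, this is a point of $X(S/\mathfrak n^i)$ reducing to $\pi$. By
Lemma~\ref{le:smooth} it lifts to
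$\rho\colon\Gamma\to A_{i+1}^\times$. The components of $\rho(g)$ of
non-zero degree lie in the square zero ideal
$\kk H\otimes\mathfrak n^i/\mathfrak n^{i+1}$. So taking degree zero
components gives a homomorphism $\rho_{i+1}$ lifting $\rho_i$.

Eventually we obtain a homomorphism $\Gamma\to1+\Rad(\kk\hat H)$. By
Lemma~\ref{le:exponent} it defines a map
$\hat\phi\colon\kk\hat G\to\kk\hat H$ lifting $\phi$. This is
surjective modulo the square of the radical, hence surjective, and the
dimensions agree.
\end{proof}

\section{Conjugacy of gradings}\label{se:gradings}

For $0\le j\le N$, the map $\hat G\to(\bZ/p^j)^r$ defines a grading on
$\kk\hat G$, which we call the \emph{$j$th grading}. We write
$\hat G_j$ for the kernel of this map. An isomorphism
$\kk\hat G\to\kk\hat H$ \emph{respects} the $j$th gradings if it
carries each homogeneous component onto a homogeneous component. The
resulting permutation of $(\bZ/p^j)^r$ is then a group automorphism.

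\begin{theorem}\label{th:gradings}
We have $\hat\phi=\mu'\psi\mu^{-1}$, where $\mu$ and $\mu'$ are
products of twists of $\kk\hat G$ and $\kk\hat H$, and $\psi$ respects
the $N$th gradings.
\end{theorem}
\begin{proof}
Every isomorphism respects the zeroth gradings. Suppose that $\psi$
respects the $j$th gradings, with $j<N$. We show how to adjust it by
twists so that it respects the $(j+1)$st.

Let $\fd$ be the vector space of linear operators $\delta$ on
$\kk\hat G$ that preserve each component of the $j$th grading, and
satisfy
\[ \delta(xy)=\delta(x)y+x\delta(y)+\beta(v,w)xy \]
for $x$ and $y$ homogeneous of degrees $v$ and $w$. Here $\beta$ is
some symmetric $\kk$-valued function, depending on $\delta$. The
isomorphism $\psi$ identifies $\fd$ with the corresponding space for
$\hat H$. We claim the following.

\begin{quote}
For $\delta$ in a dense open subset of $\fd$, there is a product of
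twists taking the components of the $(j+1)$st grading to the
generalised eigenspaces of $\delta$.
\end{quote}

The claim applies equally to $\hat H$. Choosing $\delta$ in both open
sets then completes the inductive step.

To prove the claim, we first describe $\fd$. Write $\delta(g)=d(g)g$
with $d(g)\in\kk\hat G_j$, and decompose $d$ according to conjugacy
classes. The component on a class $\Sigma\ne\{1\}$ is an arbitrary
cocycle, and defines a derivation. The component on $\{1\}$ is a
function $t\colon\hat G\to\kk$ with $t(gh)=t(g)+t(h)+\beta(g,h)$.
Writing $\ft$ for the space of these functions, we have
\[ \fd=\ft\oplus\bigoplus_{\{1\}\ne\Sigma\subseteq\hat G_j}
Z^1(\hat G,\kk\Sigma). \]
For $t\in\ft$ and $m\in\hat G_j$ we have
\begin{equation}\label{eq:t}
t(mg)-t(g)=t(m)-t(1).
\end{equation}
So $t-t(1)$ is a homomorphism on $\hat G_j$. It kills $p$th powers,
and it kills $C$ because $\beta$ is symmetric. Thus $t$ factors
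through $(\bZ/p^{j+1})^r$. Conversely, every function on
$(\bZ/p^{j+1})^r$ satisfying~\eqref{eq:t} lies in $\ft$. Since $\kk$
is infinite, we may fix $t_0\in\ft$ that is injective on
$(\bZ/p^{j+1})^r$.

Let $\fd_0$ be the sum of $\ft$ and the terms with
$\Sigma\subseteq\hat G_{j+1}$. We next show that each element of
$\fd_0$ has just one eigenvalue on each component
$(\kk\hat G_{j+1})g$. Elements of $\ft$ act there as scalars, so
consider the derivation $\delta$ given by a cocycle $d$ with values in
$\kk\hat G_{j+1}$. Since $[\hat G_{j+1},\hat G]\subseteq C^p$, these
values are central modulo $I^2$. So $d$ is a homomorphism modulo
$I^2$, and vanishes modulo $I^2$ on the Frattini subgroup, which
contains $\hat G_{j+1}$. It follows that $\delta$ preserves the
filtration of $(\kk\hat G_{j+1})g$ by powers of $I$, and acts on the
filtered quotients by $xg\mapsto x\,d(g)g$. Its only eigenvalue is
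therefore the augmentation of $d(g)$.

These eigenvalues are linear functions on $\fd_0$, and they are
distinct at $t_0$. So on a dense open subset of $\fd_0$, the
generalised eigenspaces are the components of the $(j+1)$st grading.

Now choose cocycles $d_1,\dots,d_n$ spanning the remaining terms of
$\fd$, where $d_i$ has values in the $\bF_p$-span of the class of an
element $m_i\in\hat G_j\setminus\hat G_{j+1}$. Let $\delta_i$ be the
corresponding derivations, and let $\mu_{\mathbf s}$ be the composite
of the corresponding families $\mu_{s_i}$. This preserves each
component of the $j$th grading. So
\[ (\mathbf s,\delta)\mapsto
\mu_{\mathbf s}\,\delta\,\mu_{\mathbf s}^{-1} \]
is a morphism from an open subset of $\mathbb A^n\times\fd_0$ to
$\fd$. By~\eqref{eq:derivative} and~\eqref{eq:t}, the image of its
differential at $(0,t_0)$ contains $\fd_0$ and the elements
\[ [t_0,\delta_i]=(t_0(m_i)-t_0(1))\,\delta_i. \]
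The scalars here are non-zero. So the differential is surjective, the
morphism is dominant, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:isoclinic}]
Let $\psi$ be as in Theorem~\ref{th:gradings}. It induces an
isomorphism $\hat G/C\to\hat H/H'$. If $g_i\in\hat G$ corresponds to
$h_i\in\hat H$ under this, for $i=1,2$, then $\psi(g_i)$ is $h_i$
times a unit in the central subalgebra $\kk H'$. So
\begin{equation}\label{eq:commutators}
\psi([g_1,g_2])=[h_1,h_2].
\end{equation}
Thus $\psi$ restricts to an isomorphism $C\to H'$ compatible with the
commutator maps. So $\hat G$ and $\hat H$ are isoclinic, and hence so
are $G$ and $H$.
\end{proof}

\section{The action on the centre}\label{se:centre}

From now on $p$ is odd, and we identify $H'$ with $C$ by means of
$\psi$. We write $\bZ_p$ for the $p$-adic integers, and tensor
products of modules are over $\bZ_p$.

\begin{definition}
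A \emph{bracket module} is a finitely generated $\bZ_p$-module $\fa$
with an alternating bilinear map $[\ ,\ ]\colon\fa\times\fa\to C$,
together with a submodule $K_\fa$ of finite index in the radical
$R_\fa$ of this map. We set $Z_\fa=R_\fa/K_\fa$. An \emph{isometry} of
bracket modules is an isomorphism preserving the bracket and taking
$K_\fa$ onto $K_\fb$. Orthogonal sums $\perp$ are always understood to
be compatible with the submodules $K$, and $-\fa$ denotes $\fa$ with
the bracket negated.

A \emph{morphism} $\fa\to\fb$ is a pair of linear maps
$\theta\colon\fa\to\fb$ and $\theta'\colon\fb\to\fa$ such that
\[ \theta K_\fa\subseteq K_\fb,\qquad
\theta'K_\fb\subseteq K_\fa,\qquad [\theta a,b]=[a,\theta'b]. \]
\end{definition}

\begin{lemma}\label{le:Fitting}
Let $(\theta,\theta')$ be a morphism $\fa\to\fb$. Let $\fa_1$ and
$\fb_1$ be the Fitting summands on which $\theta'\theta-1$ and
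$\theta\theta'-1$ are topologically nilpotent. These are orthogonal
summands, and there is an isometry $\fa_1\to\fb_1$ that agrees with
$\theta$ on the elements fixed by $\theta'\theta$.
\end{lemma}
\begin{proof}
The projection onto $\fa_1$ is a polynomial in $\theta'\theta$, so it
is self-adjoint and preserves $K_\fa$. The same applies to $\fb_1$.
Since $p$ is odd, the binomial series defines
$(\theta'\theta)^{-1/2}$ on $\fa_1$. The map
$\theta(\theta'\theta)^{-1/2}$ is the required isometry.
\end{proof}

For a finitely generated $\bZ_p$-module $R$, let $W[[R]]$ be the
completed group algebra. It has a continuous derivation
$d\colon W[[R]]\to W[[R]]\otimes R$, with $dg=g\otimes g$ for
$g\in R$, which identifies the target with the module of continuous
differentials. We write $\dlog u=u^{-1}du$.

\begin{definition}
A \emph{nonlinear isometry} $\fa\to\fb$ consists of
\begin{enumerate}[label={\rm(\roman*)}]
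\item an isomorphism of $W$-algebras
$\sigma\colon W[[R_\fa]]\to\cO=W[[R_\fb]]$ that induces an isomorphism
$\kk Z_\fa\to\kk Z_\fb$, and
\item an $\cO$-linear isomorphism
$J\colon\cO\otimes\fa\to\cO\otimes\fb$ preserving the bracket, such
that $J\zeta=\dlog\sigma(\zeta)$ for $\zeta\in R_\fa$.
\end{enumerate}
\end{definition}

Recall that the operation $g+h=gh[g,h]^{-1/2}$ makes $G$ into a Lie
ring $\fg$, from which $G$ may be recovered (Baer~\cite{Baer}). Set
\[ \fa=\fg\times_{G/C}\bZ_p^r,\qquad K_\fa=\ker(\fa\to\fg). \]
Then $\fa$ is a bracket module with torsion submodule $C$. The Lie
ring of $\hat G$ is $\fa/q\fa$, and we have $Z(\hat G)=R_\fa/q\fa$ and
$Z(G)=Z_\fa$. Define $\fb$ from $H$ in the same way.

\begin{proposition}\label{pr:nonlinear}
For these bracket modules there is a nonlinear isometry $\fa\to\fb$ in
which $\sigma$ is the identity on $C$.
\end{proposition}
\begin{proof}
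Consider isomorphisms $\alpha$ between the algebras $\kk\hat G$ and
$\kk\hat H$, or from one of them to itself. Call $\alpha$
\emph{admissible} if $\alpha_Z$ lifts to an isomorphism $\sigma$ of
completed group algebras that fixes $C$ and admits a map $J$ as
in~(ii). By the chain rule, composites and inverses of admissible
isomorphisms are admissible. If $\hat\phi$ is admissible then its
$\sigma$ also lifts $\phi_Z$, and so (i) holds. By
Theorem~\ref{th:gradings}, it is enough to treat twists and the map
$\psi$.

For a twist $\mu_s$, use the notation of Lemma~\ref{le:twist-centre}.
Let $x=m^{p^a}\in R_\fa$, choose $w\in W$ lifting $s^{p^a}$, and set
\[ u=1+w(x-1),\qquad
\sigma(\zeta)=u^{\lambda(\zeta)/p^a}\zeta,\qquad
J(g)=g+wxu^{-1}\lambda(g)\,m. \]
By part (i) of that lemma, $\sigma$ lifts $(\mu_s)_Z$, and by part
(ii), $J$ preserves the bracket. We have
$J\zeta=\dlog\sigma(\zeta)$. Since $1+s\lambda(m)\ne0$, the element
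$1+wxu^{-1}\lambda(m)$ is a unit. So $J$ is invertible, as is its
restriction to the radical, and therefore $\sigma$ is invertible.

For $\psi$, lift the induced automorphism of $(\bZ/q)^r$ to
$\bZ_p^r$. Both $\fa$ and $\fb$ are additively $\bZ_p^r\oplus C$. So
by~\eqref{eq:commutators} we obtain an isomorphism of Lie rings
$\fa\to\fb$ fixing $C$. It induces a group isomorphism
$\gamma\colon\hat G\to\hat H$, which is clearly admissible. We have
$\gamma^{-1}\psi(g)=u(g)g$ for a homomorphism
$u\colon\hat G/C\to1+\Rad(\kk C)$. Lift $u$ to a homomorphism
$\tilde u$ from $\fa/C=\bZ_p^r$ to the units of augmentation one in
$W[C]$. Then $\sigma(\zeta)=\tilde u(\zeta)\zeta$ and
$J(g)=g+\dlog\tilde u(g)$ show that $\gamma^{-1}\psi$ is admissible.
\end{proof}

\section{Logarithmic derivatives}\label{se:dlog}

We shall extract linear maps from $J$ by taking coefficients of group
elements. The next lemma tells us which coefficients to take. Part
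(ii) is a form of the Cartier invariance of logarithmic differentials.

\begin{lemma}\label{le:dlog}
Let $Z$ be a finite abelian $p$-group, written additively, and let
$u\in W[Z]^\times$. Write $\dlog u=\sum_{g\in Z}g\otimes\omega_g$,
with $\omega_g\in W\otimes Z$.
\begin{enumerate}[label={\rm(\roman*)}]
\item If $u\equiv1\pmod p$ then $\omega_g=0$ whenever $pg=0$.
\item Suppose that $Z$ has exponent $p^t>1$, and let
$T=Z/\ker(p^{t-1})$. Let $\bar\omega_g$ be the image of $\omega_g$ in
$\kk\otimes T$, and let $\ell=\sum_{g\in Z}\bar\omega_g$. Then
\[ \bar\omega_0=F^t\ell,\qquad
\sum_{pg=0}\bar\omega_g=F^{t-1}\ell. \]
For $g$ of order $p$, the element $\bar\omega_g$ lies in a subspace of
dimension at most one that does not depend on $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Write $u=\exp(py)$ with $y=\sum y_gg$. Then
$\omega_g=y_g\otimes pg$.

(ii) Every linear form on $T$ is the reduction modulo $p$ of a
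homomorphism $\chi\colon Z\to\bZ/p^t$. Given $\chi$, let $\partial$ be
the derivation of $\kk Z$ with $\partial g=\chi(g)g$, and set
\[ w=u^{-1}\partial u=\sum_g\chi(\bar\omega_g)\,g\in\kk Z. \]
We have $\partial^p=\partial$, and the operator $\partial+w$ is
conjugate to $\partial$ by $u$. So Jacobson's formula~\cite{Jacobson},
$(\partial+w)^p=\partial^p+w^p+\partial^{p-1}(w)$, gives
$w^p=w-\partial^{p-1}(w)$. This says that $w^p$ is the part of $w$
supported on the $g$ with $\chi(g)\equiv0\pmod p$. By induction, for
$j\le t$ the part supported on the $g$ with
$\chi(g)\equiv0\pmod{p^j}$ is $w^{p^j}$.

For $j=t$ this is the scalar $\chi(\ell)^{p^t}$, which gives the first
formula. For $j=t-1$ we find that if $pg=0$ then
\[ \bar\omega_g=F^{t-1}\sum_{p^{t-1}x=g}\bar\omega_x. \]
This gives the second formula. If the sum is not empty, it runs over
the preimage of a single element $\bar x\in T$. It is then the
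coefficient of $\bar x$ in the logarithmic derivative of the image of
$u$ in $\kk T$. That form is closed, so the exterior product of this
coefficient with $\bar x$ is zero. If $g\ne0$ then $\bar x\ne0$, and
so $\bar\omega_g\in\kk\bar x$.
\end{proof}

\section{Doubling}\label{se:doubling}

In this section and the next, $\fa$ and $\fb$ are bracket modules,
each with torsion submodule $C$ contained in the radical, and
$(\sigma,J)$ is a nonlinear isometry fixing $C$.

Taking a coefficient of $J$ gives a linear map compatible with the
submodules $K$, but we have no control over its adjoint. To control
both at once, we use several copies of $\sigma$, and choose coordinates
partly from $\fa$ and partly from $\fb$. We also arrange to eliminate a
common summand. So suppose that
\[ \fa=\fs\perp\fa_2,\qquad\fb=\fs\perp\fb_2, \]
where $\fs$ may be zero, and set $\fc=\fa_2\perp(-\fb_2)$.

Let $B$ be a free $\bZ_p$-module with a symmetric bilinear form and an
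orthogonal basis $e_1,\dots,e_{2n}$, of which $n$ elements have square
$1$ and $n$ have square $-1$. Write $B=B^+\oplus B^-$ with both
summands totally isotropic. Let $o$ be an isometry of $B$ preserving
these summands. Its restriction to $B^-$ can be any automorphism. In
the bracket module $\fp=(\fa\perp(-\fb))\otimes B$, consider the
submodules
\begin{align*}
E_1&=\{(x,-ox)\mid x\in\fs\otimes B\},\\
E_2&=(\fa_2\otimes B^+)\oplus(\fb_2\otimes B^-),\\
Y&=(\fa_2\otimes B^-)\oplus(\fb_2\otimes B^+).
\end{align*}
Both $E=E_1\oplus E_2$ and $Y$ are totally isotropic, $E_1$ is
orthogonal to $Y$, and $E_2\oplus Y=\fc\otimes B$. We write
$R_E=E\cap R_\fp$, $K_E=E\cap K_\fp$ and $Z_E=R_E/K_E$, and similarly
for the other submodules.

Let $\cR=W[[R_\fb\otimes B]]$, the completed tensor product of $2n$
copies of $\cO$. Define a homomorphism $u\colon R_\fp\to\cR^\times$ by
sending $(\zeta,\zeta')\otimes e_i$ to $\sigma(\zeta)\zeta'$ in the
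$i$th factor. Then $\dlog u$ is the restriction of the map
\[ D\colon\cR\otimes\fp\to\cR\otimes\fb\otimes B,\qquad
(a,b)\otimes e_i\mapsto(J_ia+b)\otimes e_i, \]
where $J_i$ is the copy of $J$ over the $i$th factor. Since $J$
preserves the bracket, the kernel of $D$ is totally isotropic.

Modulo the maximal ideal, all the $J_i$ agree. Write their common
value in block form as $(J_{ij})_{1\le i,j\le2}$, with the first block
corresponding to $\fs$. Then modulo the maximal ideal, $D|_E$ is the
direct sum of
\begin{equation}\label{eq:blocks}
\begin{pmatrix}J_{11}-o&J_{12}\\J_{21}&J_{22}\end{pmatrix}
\text{ over }B^+,\qquad
\begin{pmatrix}J_{11}-o&0\\J_{21}&1\end{pmatrix}
\text{ over }B^-.
\end{equation}
The same description applies to the radicals. If $o$ is replaced by an
indeterminate $\nu$, these matrices have non-zero determinants; for
the first, put $\nu=0$. We assume from now on that the eigenvalues of
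$o$ modulo $p$ avoid the finitely many zeros of these determinants.

\begin{lemma}\label{le:basis}
The map $D\colon\cR\otimes E\to\cR\otimes\fb\otimes B$ is an
isomorphism. The map $u$ induces isomorphisms $W[[R_E]]\cong\cR$ and
$\kk Z_E\cong\kk[Z_\fb\otimes B]$.
\end{lemma}
\begin{proof}
The first two maps are surjective, by~\eqref{eq:blocks} and Nakayama's
lemma. As modules we have $E\cong\fb\otimes B$ and
$R_E\cong R_\fb\otimes B$. A surjective endomorphism of a Noetherian
module or ring is bijective, so both maps are isomorphisms. The
elements of $u(K_\fp)$ have trivial image in $\kk[Z_\fb\otimes B]$, so
the third map is defined and surjective. Since $|Z_\fa|=|Z_\fb|$, the
dimensions agree.
\end{proof}

Let $\Xi\colon\cR\otimes Y\to\cR\otimes E_2$ be the $E_2$-component of
$(D|_E)^{-1}D$. For $y\in Y$, the element $y-(D|_E)^{-1}Dy$ is in the
kernel of $D$. Bracketing two such elements gives
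\begin{equation}\label{eq:skew}
[\Xi y,y']+[y,\Xi y']=0.
\end{equation}
Set $Z=Z_{E_2}$. Apply the homomorphism $\cR\cong W[[R_E]]\to W[Z]$ to
the coefficients of $\Xi$, and write the result as
$\sum_{g\in Z}g\,\xi_g$. Extend each
$\xi_g\colon W\otimes Y\to W\otimes E_2$ by zero on $W\otimes E_2$.

\begin{proposition}\label{pr:xi}
If $pg=0$ then $(\xi_g,-\xi_g)$ is a morphism from
$W\otimes\fc\otimes B$ to itself.
\end{proposition}
\begin{proof}
Skewness follows from~\eqref{eq:skew} and the fact that $E_2$ is
totally isotropic. For $y\in R_Y$, the chain rule shows that
$(D|_E)^{-1}Dy$ is $\dlog u(y)$ computed in $W[[R_E]]$. So the image
of $\xi_gy$ in $W\otimes Z$ is the coefficient $\omega_g$ for the
image of $u(y)$ in $W[Z]$. If $y\in K_Y$ then this image of $u(y)$ is
congruent to $1$ modulo $p$, by Lemma~\ref{le:basis}. So
$\xi_gy\in W\otimes K_{E_2}$ by Lemma~\ref{le:dlog}\,(i).
\end{proof}

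Finally, let $\ell\colon\kk\otimes R_Y\to\kk\otimes R_{E_2}$ be the
reduction of $\Xi$ modulo the maximal ideal. Consider the Schur
complement
\[ S(\nu)=J_{22}+J_{21}(\nu-J_{11})^{-1}J_{12}, \]
an isomorphism from $\kk(\nu)\otimes R_{\fa_2}$ to
$\kk(\nu)\otimes R_{\fb_2}$. Inverting the
matrices~\eqref{eq:blocks}, we find that
\begin{equation}\label{eq:ell}
\ell=S(o)\text{ on }R_{\fa_2}\otimes B^-,\qquad
\ell=S(o)^{-1}\text{ on }R_{\fb_2}\otimes B^+.
\end{equation}

\section{Linearisation}\label{se:linear}

\begin{theorem}\label{th:linear}
Let $\fa$ and $\fb$ be bracket modules, each with torsion submodule
$C$ contained in the radical. If there is a nonlinear isometry
$\fa\to\fb$ fixing $C$, then there is an isometry $\fa\to\fb$ fixing
$C$.
\end{theorem}
\begin{proof}
We first find a common summand containing $C$. Apply
Section~\ref{se:doubling} with $\fs=0$ and $n=1$. The components
\[ \theta\colon\fa\otimes B^-\to\fb\otimes B^-,\qquad
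\theta'\colon\fb\otimes B^+\to\fa\otimes B^+ \]
of $\xi_0$ form a morphism $W\otimes\fa\to W\otimes\fb$, by
Proposition~\ref{pr:xi}. Since $J$ is the identity on $C$, the map $D$
agrees on the two copies of $C\otimes B$ in $\fp$. So $\theta$ and
$\theta'$ are the identity on $C$. Applying a $\bZ_p$-linear
retraction $W\to\bZ_p$ gives a morphism $\fa\to\fb$ with the same
property. Now Lemma~\ref{le:Fitting} gives isometric orthogonal
summands containing $C$, with the isometry fixing $C$.

We may therefore write $\fa=\fs\perp\fa_2$ and $\fb=\fs\perp\fb_2$
with $C\subseteq\fs$, and we choose $\fs$ of largest possible rank.
The modules $\fa_2$ and $\fb_2$ are torsion free of the same rank.
Suppose that they are non-zero. We shall find a non-zero common
summand, which will be a contradiction.

Replace $K_\fa$ and $K_\fb$ by $pK_\fa$ and $pK_\fb$. This does not
change the morphisms between $\fa_2$ and $\fb_2$. The pair
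$(\sigma,J)$ is still a nonlinear isometry, because the relevant
ideals modulo $p$ have been replaced by their Frobenius powers. Now
$Z_\fc$ has exponent $p^t>1$. Let $T=Z_\fc/\ker(p^{t-1})$.

Let $\cE$ be the ring of morphisms $\fc\to\fc$. It has the involution
$(\theta,\theta')^*=(\theta',\theta)$, and acts on $T$ through
$\theta$. Let $e_\fa$ and $e_\fb$ be the idempotents for the two
summands of $\fc$. Choose a simple $\cE$-submodule $V$ of $T$. Set
$V_\fa=e_\fa V$ and $V_\fb=e_\fb V$, and let $\bF$ be the finite field
$\End_\cE(V)$. It is enough to find
\begin{equation}\label{eq:goal}
x\in e_\fb\cE e_\fa\quad\text{with}\quad x^*x=-1\text{ on }V_\fa,
\end{equation}
and to show that $V_\fa\ne0$. For then $x$ and $-x^*$ give a morphism
$\fa_2\to\fb_2$ for which the summands in Lemma~\ref{le:Fitting} are
non-zero.

Apply Section~\ref{se:doubling} with this $\fs$. We take $o|_{B^-}$ to
have irreducible characteristic polynomial modulo $p$, of large degree
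$n$. Its eigenvalues are distinct, and as $o$ varies infinitely many
eigenvalues occur. Lemma~\ref{le:dlog}\,(ii), applied to the units
$u(y)$, shows that as operators on $\kk\otimes T\otimes B$ we have
\begin{equation}\label{eq:top}
\xi_0=F^t\ell,\qquad \sum_{pg=0}\xi_g=F^{t-1}\ell,\qquad
\operatorname{rank}\xi_g\le1\ \text{ for $g$ of order $p$}.
\end{equation}
By Proposition~\ref{pr:xi}, these $\xi_g$ are skew elements of
$W\otimes\cE\otimes\End(B)$. So $\ell$ is induced by the skew element
$F^{-t}\xi_0$. In particular it preserves $\kk\otimes V\otimes B$, and
commutes with $\bF$ there. Evaluating~\eqref{eq:ell} on eigenvectors
of $o$, we see that $S(\nu)$ induces an $\bF$-linear isomorphism
\[ S_V(\nu)\colon\kk(\nu)\otimes V_\fa\to\kk(\nu)\otimes V_\fb. \]
Thus $V_\fa$ and $V_\fb$ have the same dimension, and are non-zero.

If the annihilator of $V$ in $\cE$ is not stable under the involution,
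then the actions of $x$ and $x^*$ on $V$ may be prescribed
independently in $\End_\bF(V)$. So~\eqref{eq:goal} can be solved.

Otherwise, the involution descends to $\End_\bF(V)$. It is the adjoint
with respect to a non-degenerate hermitian, alternating or symmetric
form $h$ on $V$, for which $V_\fa$ and $V_\fb$ are orthogonal. To
solve~\eqref{eq:goal} we need an isometry $(V_\fa,h)\to(V_\fb,-h)$.
Over a finite field, non-degenerate hermitian and alternating forms
are determined by their dimension. So we may assume that $h$ is
symmetric, and we must compare discriminants.

In this case, $\kk\otimes V\otimes B$ is a direct sum of spaces with
non-degenerate symmetric forms, one for each embedding of $\bF$ in
$\kk$. Each $\xi_g$ in~\eqref{eq:top} acts skewly on each summand, and
so has even rank there. Hence it is zero if $g\ne0$.
So~\eqref{eq:top} gives $F\ell=\ell$ on $\kk\otimes V\otimes B$. Since
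$o$ is fixed by $F$, the rational functions $S_V$ and $FS_V$ agree at
all the eigenvalues of $o|_{B^-}$, and are therefore equal. Thus $S_V$
is defined over $\bF_p(\nu)$. Its determinant $\Delta(\nu)$, with
respect to $\bF$-bases of $V_\fa$ and $V_\fb$, lies in $\bF(\nu)$.

The $\nu$-eigenspace of $o$ on $\kk\otimes B^-$ is dual to the
$\nu^{-1}$-eigenspace on $\kk\otimes B^+$. So by~\eqref{eq:ell} the
skewness of $\ell$ says that
\[ -h\bigl(S_V(\nu)a,\,S_V(\nu^{-1})a'\bigr)=h(a,a')
\qquad(a,a'\in V_\fa). \]
This holds for infinitely many values of $\nu$, and hence identically.
So $\Delta(\nu)\Delta(\nu^{-1})$ is a non-zero constant, the ratio of
the two discriminants. It follows that $\Delta$ has neither a zero nor
a pole at $\nu=1$, and that the ratio is $\Delta(1)^2$. This is a
square in $\bF$, so the forms are isometric.
\end{proof}

\section{Groups, classifying spaces and blocks}\label{se:proofs}

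\begin{proof}[Proof of Theorem~\ref{th:main}]
Extend scalars to the algebraic closure of $\kk$. By
Proposition~\ref{pr:nonlinear} and Theorem~\ref{th:linear}, there is
an isometry $\fa\to\fb$ fixing $C$. It induces an isomorphism of Lie
rings $\fa/K_\fa\to\fb/K_\fb$. These are the Lie rings of $G$ and $H$,
so $G\cong H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:BG}]
For any finite group $H$, the derived endomorphism algebra of $\kk$
over $C^*BH$ is $C_*\Omega BH\phat$. The homotopy groups of $BH\phat$
are finite $p$-groups, and its fundamental group is $H/O^p(H)$. See
Section~1.8 of~\cite{Benson} for these facts.

A quasi-isomorphism may be realised between strictly unital minimal
models, where it preserves the augmentations for degree reasons. So
$H_*\Omega BH\phat\cong\kk G$, concentrated in degree zero. It follows
that the universal cover of $BH\phat$ is contractible, and that
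$\kk[H/O^p(H)]\cong\kk G$. Now apply Theorem~\ref{th:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:blocks}]
By a theorem of Puig~\cite{Puig}, a nilpotent block with defect group
$D$ is a matrix algebra over $\kk D$. So its basic algebra is $\kk D$,
and Theorem~\ref{th:main} applies.
\end{proof}

\section{Beyond class two}

Two cases are not settled by these methods. For $2$-groups of class
two we obtain only Theorem~\ref{th:isoclinic}. The passage from
morphisms to isometries in Lemma~\ref{le:Fitting} uses a square root,
and Baer's correspondence and the splitting $B=B^+\oplus B^-$ also
need $p$ to be odd.

For groups of class three or more, the conjugates of an element need
not commute, and Definition~\ref{def:twist} no longer applies. The
examples of~\cite{GMR} show that the conclusion of
Theorem~\ref{th:main} fails in class three when $p=2$. We do not know
whether it holds in class three when $p$ is odd.

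\end{document}
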